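\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}

\title{Gluing Deodhar components: extensions of Verma modules are PSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

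\begin{abstract}
\noindent\textbf{Abstract:} A Richardson cell in the flag variety is a disjoint union of Deodhar components. Counting the components gives a Kazhdan--Lusztig $R$-polynomial. The way they are glued together gives the homology of the cell, and with it the Ext groups between two Verma modules. A rule for these groups has been sought since the work of Gabber and Joseph in 1981.

We prove that computing the dimensions of Ext groups between Verma modules for $\mathfrak{sl}_n$ is PSPACE-complete, and remains PSPACE-hard if an error factor of $2^{n^{1-\delta}}$ is allowed. So, these dimensions have no combinatorial interpretation unless the polynomial hierarchy collapses, and not even a signed one unless $\PSPACE=\mathsf{P}^{\#\mathsf{P}}$. The Betti numbers of real Richardson cells are PSPACE-hard in the same way.

The reason is a universality theorem. Up to a degree shift and an arbitrarily small relative error, a real or complex Richardson cell can have the homology of a torus tensored with the reduced homology of any finite simplicial complex. In particular, every prime occurs as torsion.
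\end{abstract}

\section{Introduction} \label{sec:intro}

Deodhar \cite{deodhar} cut each Richardson cell $\calR_{u,v}$ of the flag variety into pieces, each the product of a torus and an affine space. Adding up the pieces counts the points of $\calR_{u,v}$ over a finite field, and so computes the $R$-polynomial. Finer invariants depend on how the pieces are attached to one another. Dudas \cite{dudas} showed that they need not form a stratification. Marcott \cite{marcott} posed the problem of describing their boundaries in the Grassmannian, and Singh \cite{singh} has obtained further closure relations there.

The basic invariant that sees the attachments is homology. Over $\rr$, the connected components of intersections of Bruhat cells were studied in \cite{rietsch,ssv}, and homotopy types have been found in small rank \cite{alves}. Over $\cc$, the homology of $\calR_{u,v}$ computes the groups $\Ext^i(M_u,M_v)$ between Verma modules in category $\mathcal{O}$. Gabber and Joseph \cite{gj} suggested that their dimensions are the coefficients of the $R$-polynomial, up to sign, and Boe \cite{boe} found a counterexample. Results in extreme degrees appear in \cite{carlin,mazorchuk,abe}. Galashin and Lam \cite{gl} identified these groups with a form of Khovanov--Rozansky homology and computed them for top-dimensional positroid varieties with coprime parameters. They list the general computation as a classical open problem.

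We take up three questions.
\begin{itemize}
\item[(1)] Which patterns of attachment occur in Richardson cells?
\item[(2)] Which homology groups result from the gluing?
\item[(3)] Is there a combinatorial rule for the Betti numbers of $\calR_{u,v}$, or for $\dim\Ext^i(M_u,M_v)$?
\end{itemize}

Section \ref{sec:graphs} supplies examples for question (1). Theorem \ref{thm:realization} attaches to a bipartite graph $\Gamma$ an explicit Richardson cell, which is stratified by the independent sets of $\Gamma$. Up to a torus, it is the cluster variety of $\Gamma$ with principal coefficients. Lam and Speyer \cite{ls} study the cohomology of such varieties through a spectral sequence assembled from independence complexes of induced subgraphs.

Section \ref{sec:homology} treats question (2). We replace each vertex of a graph $G$ by $m$ copies. Theorem \ref{thm:homology} shows that, as $m$ grows, the independence complex of $G$ accounts for the homology of the Richardson cell up to an exponentially small relative error. This removes the need to understand any differentials. Up to a shift, independence complexes of bipartite graphs have arbitrary homology, so the same is true of Richardson cells in this approximate sense.

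Section \ref{sec:complexity} settles question (3) in the negative, under standard hypotheses in complexity theory. Our main result, Theorem \ref{thm:main}, says that computing $\dim\Ext^i(M_u,M_v)$ for $u,v\in\mathfrak{S}_n$ is $\PSPACE$-complete, and that even a very rough approximation is $\PSPACE$-hard. The coefficients of $R$-polynomials are signed counts of explicit objects. Corollary \ref{cor:norule} shows that no signed count, of Deodhar components or of anything else, can repair the formula of Gabber and Joseph, unless $\PSPACE=\mathsf{P}^{\#\mathsf{P}}$.

Betti numbers were already known to be $\PSPACE$-hard for varieties given by arbitrary equations \cite{scheiblechner} and for clique complexes \cite{rudolph}; see also \cite{ck}. In our setting the input is only a pair of permutations.

\section{Background and notation} \label{sec:background}

\subsection{Richardson cells}

Let $\ff$ be $\rr$ or $\cc$. We identify $v\in\mathfrak{S}_n$ with the matrix having a $1$ in row $v(j)$ of column $j$, so that $v^T=v^{-1}$. Let $B^+$ and $B^-$ be the groups of invertible upper and lower triangular matrices. For $u\le v$ in Bruhat order, the \textit{Richardson cell}
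\[
\calR_{u,v}=(B^+vB^+\cap B^-uB^+)/B^+
\]
is a smooth variety of dimension $d=\ell(v)-\ell(u)$. Its Deodhar components have the form $\ff^{a}\times(\ff^*)^{d-2a}$, and the $R$-polynomial $R_{u,v}(q)$ is the sum of the corresponding terms $q^a(q-1)^{d-2a}$ \cite{deodhar}.

A position in the matrix $v$ is \textit{free} if it lies above the $1$ in its column and to the left of the $1$ in its row. Let $\calZ_v$ be the set of matrices obtained from $v$ by filling the free positions arbitrarily. We use three standard facts.
\begin{itemize}
\item[(F1)] The map $\calZ_v\to B^+vB^+/B^+$ is an isomorphism. So, $\calR_{u,v}\cong\calZ_v\cap B^-uB^+$.
\item[(F2)] We have $\calZ_v^T=\calZ_{v^{-1}}$. If $\ell(vv')=\ell(v)+\ell(v')$, then multiplication $\calZ_v\times\calZ_{v'}\to\calZ_{vv'}$ is an isomorphism.
\item[(F3)] A matrix lies in $B^-uB^+$ if and only if each of its Northwest submatrices has the same rank as the corresponding submatrix of $u$.
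\end{itemize}

\subsection{Verma modules}

Let $M_w$ be the Verma module for $\mathfrak{sl}_n(\cc)$ of highest weight $-w\rho-\rho$. All Ext groups are taken in category $\mathcal{O}$.

\begin{theorem}[Section 3 of \cite{bgs} and Proposition 4.2.1 of \cite{rsw}; see also \cite{gl}] \label{thm:ext}
For $u\le v$ and $d=\ell(v)-\ell(u)$,
\[
\Ext^i(M_u,M_v)\cong H_c^{d+i}(\calR_{u,v}(\cc);\cc)\cong H_{d-i}(\calR_{u,v}(\cc);\cc).
\]
\end{theorem}

The second isomorphism is Poincar\'e duality.

\subsection{Independence complexes}

Graphs are finite and simple, and $a\sim b$ means that $a$ and $b$ are adjacent. The \textit{independence complex} $\Ind(G)$ is the simplicial complex of independent sets of $G$, including the empty set. Homology has coefficients in a fixed field $\Bbbk$, and $P_X(t)$ is the Poincar\'e polynomial of a space $X$. Set
\[
\widetilde P_G(t)=\sum_{r\ge0}\dim\widetilde H_{r-1}(\Ind(G))\,t^r .
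\]
For a polynomial $P$, write $\|P\|$ for the sum of the absolute values of its coefficients.

\subsection{Combinatorial interpretations}

A function is in $\#\mathsf{P}$ if it counts objects of polynomial size that can be recognized in polynomial time. This is the usual formal meaning of having a \textit{combinatorial interpretation} \cite{pak}. A \textit{signed combinatorial interpretation} is an expression as a difference of two such functions. Deodhar's formula gives one for the coefficients of $R_{u,v}(q)$. The polynomial hierarchy $\mathsf{PH}$ and the class $\mathsf{P}^{\#\mathsf{P}}$ are contained in $\PSPACE$, and both containments are expected to be strict.

\section{Richardson cells from bipartite graphs} \label{sec:graphs}

In this section, $\Gamma$ is a bipartite graph with vertex set $V=L\sqcup R$ and edge set $E$, in which every vertex has degree at least two. Fix total orders on $L$ and $R$, and set $n=2|E|$.

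For $p\ge2$, call the standard basis of $\ff^{2p}$ $\be_1,\bff_1,\dots,\be_p,\bff_p$, in this order. Let $v_p$ and $\omega_p$ be the permutation matrices with columns
\begin{align*}
v_p&:\quad \be_2,\dots,\be_p,\ \bff_p,\ \be_1,\ \bff_1,\dots,\bff_{p-1},\\
\omega_p&:\quad \be_1,\dots,\be_{p-1},\ \bff_1,\ \be_p,\ \bff_2,\dots,\bff_p.
\end{align*}
In both lists, $\be_i$ comes before $\bff_i$ for every $i$.

\begin{definition} \label{def:uv}
Divide the rows of an $n\times n$ matrix into consecutive \textit{pairs}, indexed by the edges $ab$ ($a\in L$, $b\in R$) in lexicographic order of $(a,b)$. The pairs with the same $a$ form the \textit{block} of $a$. Divide the columns in the same way, using lexicographic order of $(b,a)$, so that their blocks are indexed by $R$.

Let $w$ be the permutation matrix with a $2\times2$ identity matrix wherever a row pair and a column pair belong to the same edge. Let $w^\times$ have $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in these places instead. Let $v_L=\bigoplus_{a\in L}v_{\deg a}$, and define $v_R$, $\omega_L$, $\omega_R$ likewise. Set
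\[
u=\omega_L^T\,w^\times\,\omega_R,\qquad v=v_L^T\,w\,v_R,\qquad \calR_\Gamma=\calR_{u,v}.
\]
\end{definition}

\begin{theorem} \label{thm:realization}
The Richardson cell $\calR_\Gamma$ has dimension $d=3|E|$. It is isomorphic to $Y_\Gamma\times(\ff^*)^{d-2|V|}$, where
\[
Y_\Gamma=\Big\{(x,x',y)\in\ff^V\times\ff^V\times(\ff^*)^V:\ x_ax_a'+1=y_a\prod_{b\sim a}x_b\ \text{ for all }a\in V\Big\}.
\]
\end{theorem}

The equations show that $\{a:x_a=0\}$ is an independent set at every point. The locus where this set equals $I$ is $\ff^{|I|}\times(\ff^*)^{d-2|I|}$. So, $\calR_\Gamma$ is glued from pieces of the same form as Deodhar components, one for each independent set.

\begin{example}
Let $\Gamma$ be a four-cycle. Then $u=21654387$ and $v=78345612$. The independent sets are the empty set, four singletons, and two pairs, so
\[
R_{u,v}(q)=(q-1)^{12}+4q(q-1)^{10}+2q^2(q-1)^8 .
\]
\end{example}

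The proof of Theorem \ref{thm:realization} begins with a calculation at a single vertex. Let $U_i=\langle\be_i,\bff_i\rangle$ and $U_{\ge i}=U_i+\dots+U_p$. Given an invertible $2p\times2p$ matrix $Z$, let $\Phi_j$ be the span of its first $j$ columns, and let $G_i(j)$ be the projection of $\Phi_j\cap U_{\ge i}$ to $U_i$. Then $\sum_i\dim G_i(j)=j$. So, exactly one of the spaces $G_i$ grows at each step $j$. Recording its index gives the \textit{word} of $Z$, in which every letter $1,\dots,p$ appears twice. The first nonzero space among the $G_i(j)$ is the \textit{$i$th line} of $Z$.

Let $\sigma$ be the permutation matrix whose columns are $\be_i$ and $\bff_i$ at the first and second occurrences of $i$ in the word. We identify the word with $\sigma$. For instance, $\omega_p$ is the word
\[
1,2,\dots,p-1,\ 1,\ p,\ 2,3,\dots,p .
\]
At each step $j$, choose a vector of $\Phi_j\cap U_{\ge i}$ that accounts for the growth of $G_i$. These vectors give a factorization
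\begin{equation} \label{eqn:factor}
Z\in g\,h\,\sigma B^+ .
\end{equation}
Here $g$ is block lower unitriangular and $h$ is block diagonal, both with $2\times2$ blocks, and the first column of the $i$th block of $h$ spans the $i$th line.

\begin{lemma} \label{lem:vertex}
The variety of matrices in $\calZ_{v_p}$ with word $\omega_p$ is isomorphic to
\[
\big\{(\alpha_1,\dots,\alpha_p,x,x',c_1,\dots,c_{p-1}):\ xx'+1=\alpha_1\cdots\alpha_p,\ \text{ all }c_i\ne0\big\}.
\]
The $i$th line is spanned by $\alpha_i\be_i+c_ix\,\bff_i$, where $c_p=1$.
\end{lemma}

\begin{proof}
Let $Z\in\calZ_{v_p}$. For $i<p$, column $i$ of $Z$ lies in $\be_{i+1}+\langle\be_1,\bff_1,\dots,\bff_i\rangle$. Column $p$ has the form
\[
\phi=x'\be_1+\gamma_1\bff_1+\dots+\gamma_p\bff_p,\qquad\gamma_p=1,
\]
and the remaining columns are $\be_1,\bff_1,\dots,\bff_{p-1}$. Since $\sum_i\dim G_i(j)=j$ for every $j$, the word is $\omega_p$ if and only if
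\begin{itemize}
\item[(a)] $G_i(i)\ne0$ for $i<p$,
\item[(b)] $G_1(p)=U_1$,
\item[(c)] $G_p(p+1)\ne0$, and
\item[(d)] $G_i(p+i)=U_i$ for $2\le i\le p$.
\end{itemize}

Suppose the word is $\omega_p$. Then $\Phi_{i-1}\cap U_{\ge i}=0$ for $i<p$, and $\Phi_p\cap U_p=0$. Put $\be_{p+1}=\be_1$. By (a) and (c), for each $i\le p$ there is a unique vector
\[
\kappa_i=\be_{i+1}-\alpha_i\be_i-\beta_i\bff_i\in\Phi_i ,
\]
and $\alpha_i\be_i+\beta_i\bff_i$ spans the $i$th line. The vectors $\kappa_1,\dots,\kappa_{p-1},\phi$ form a basis of $\Phi_p$ and determine $Z$. Set $\theta_i=\alpha_{i+1}\cdots\alpha_p$, with $\theta_p=1$, and set $x=\beta_p$. Telescoping gives
\[
\sum_{i=1}^p\theta_i\kappa_i=(1-\theta_0)\be_1-\sum_{i=1}^p\theta_i\beta_i\bff_i .
\]
This vector involves none of $\be_2,\dots,\be_p$. So, the condition $\kappa_p\in\Phi_p$ says exactly that it equals $-x\phi$. That is,
\[
xx'+1=\theta_0,\qquad\theta_i\beta_i=x\gamma_i\quad(1\le i\le p).
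\]
By the first equation, $x$ and $\theta_i$ do not both vanish. So, there is a unique $c_i$ with $\beta_i=c_ix$ and $\gamma_i=c_i\theta_i$, and $c_p=1$.

We now translate (b) and (d). The space $G_1(p)$ is spanned by the $U_1$-components of $\kappa_1$ and $\phi$. Up to sign, their determinant is
\[
\alpha_1\gamma_1-\beta_1x'=c_1(\theta_0-xx')=c_1 .
\]
So, (b) says that $c_1\ne0$. For $i\ge2$, the space $\Phi_{p+i}$ contains $U_1+\dots+U_{i-1}$ and $\be_i$. Hence $G_i(p+i)$ is the projection of all of $\Phi_{p+i}$ to $U_i$, and is spanned by $\be_i$, $\beta_i\bff_i$ and $\gamma_i\bff_i$. So, (d) says that $c_i\ne0$.

Conversely, parameters as in the statement define vectors $\kappa_i$ and $\phi$, and thus a matrix $Z\in\calZ_{v_p}$. The pairs $(\alpha_i,c_ix)$ are nonzero, because $x=0$ forces every $\alpha_i\ne0$. This gives (a) and (c), and the previous paragraph gives (b) and (d). The entries of $Z$ are polynomials in the parameters. In the other direction, each parameter was found as the unique solution of linear equations, so it is a regular function of $Z$.
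\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realization}]
Draw $v=v_L^Twv_R$ as a wiring diagram in three stages, so that the wires passing through $w$ are grouped in pairs. The two wires of one pair never cross, since $\be_i$ precedes $\bff_i$ in $v_p$. Wires whose edges share only their endpoint in $R$ can cross only in $v_R$. Wires whose edges share only their endpoint in $L$ can cross only in $v_L^T$. All other wires can cross only in $w$. So lengths add, and by (F2) every $Z\in\calZ_v$ is uniquely a product
\[
Z=Z_L^T\,Z'\,Z_R,\qquad Z'\in\calZ_w .
\]
Here $Z_L$ and $Z_R$ are block diagonal, with one block $Z_a\in\calZ_{v_{\deg a}}$ for each vertex $a$.

We claim that $Z\in B^-uB^+$ forces $Z'=w$. Consider Northwest submatrices made of whole blocks. Their ranks are unchanged by block diagonal factors, so by (F3) they are the same for $Z'$ as for $w$. Suppose $Z'$ has a nonzero free entry. Choose a minimal Northwest submatrix of whole blocks containing one, so that all its nonzero free entries lie in its corner block. Neither $w$ nor $w^{-1}$ has an inversion inside a block. So, for each such entry, the $1$ in its row and the $1$ in its column lie outside the submatrix. The rank of the submatrix then exceeds the number of $1$'s of $w$ in it, a contradiction.

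Next, we find the double coset of $Z_L^TwZ_R$. Apply (\ref{eqn:factor}) at every vertex to get
\[
Z_L^TwZ_R\in B^-\,\sigma_L^Th_L^Tg_L^T\,w\,g_Rh_R\sigma_R\,B^+ .
\]
The entries of $g_L^T$ off the diagonal join edges $ab$ and $ab'$ with $b<b'$. So, $w^{-1}g_L^Tw$ is block upper unitriangular for the blocks indexed by $R$. Such matrices form a subgroup of $B^+$ normalized by $g_Rh_R\sigma_R$. We may therefore move $g_L^T$ to the right and absorb it into $B^+$. Symmetrically, $g_R$ is absorbed into $B^-$.

The matrix $h_L^Twh_R$ has one invertible $2\times2$ block for each edge. Factor each block as a lower triangular matrix, times a permutation matrix, times an upper triangular matrix. The permutation is the transposition exactly when the top left entry of the block is zero. The triangular factors remain triangular when moved past $\sigma_L^T$ and $\sigma_R$, since $\be_i$ precedes $\bff_i$ in every word. Hence
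\[
Z_L^TwZ_R\in B^-\,\sigma_L^Tw'\sigma_R\,B^+ ,
\]
where $w'$ is $w$ with some of its $2\times2$ identity blocks replaced by transpositions. The permutation $\sigma_L^Tw'\sigma_R$ determines the word at $b\in R$: list, for each column in the block of $b$, the row block containing its $1$. It determines the words at $L$ in the same way, and therefore $w'$ as well.

We conclude that $Z\in B^-uB^+$ if and only if $Z'=w$, every $Z_a$ has word $\omega_{\deg a}$, and the top left entry of every block of $h_L^Twh_R$ vanishes. Write $x_a,x_a',\alpha_{ab},c_{ab}$ for the parameters of Lemma \ref{lem:vertex} at a vertex $a$, where $b$ runs over the neighbors of $a$. The last condition reads
\[
\alpha_{ab}\alpha_{ba}+c_{ab}c_{ba}x_ax_b=0\qquad(a\in L,\ b\in R,\ a\sim b).
\]
The vectors $(\alpha_{ab},c_{ab}x_a)$ and $(\alpha_{ba},c_{ba}x_b)$ are nonzero. So, this equation holds if and only if there is a $t_{ab}\in\ff^*$, necessarily unique, with
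\[
\alpha_{ab}=t_{ab}c_{ba}x_b,\qquad\alpha_{ba}=-t_{ab}^{-1}c_{ab}x_a .
\]
Eliminating the $\alpha$'s turns the equations of Lemma \ref{lem:vertex} into those of $Y_\Gamma$, with
\[
y_a=\prod_{b\sim a}t_{ab}c_{ba}\quad(a\in L),\qquad y_b=\prod_{a\sim b}(-t_{ab}^{-1}c_{ab})\quad(b\in R).
\]

The $t$'s and the $c$'s that are not normalized to $1$ are coordinates on a torus of dimension $3|E|-|V|$. It remains to see that the $y$'s are part of a coordinate system on this torus. We may assume $\Gamma$ is connected. Up to sign, the product of all the $y$'s is the product of all the $c$'s, so it can replace one coordinate $c$. Choose a rooted spanning tree. Working from the leaves, replace the coordinate $t$ on the edge from each non-root vertex $a$ to its parent by $y_a$. Finally, replace the product of all the $y$'s by the $y$ at the root.
\end{proof}

\section{Homology} \label{sec:homology}

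In this section, $G$ is a bipartite graph with $N$ vertices, none of them isolated. For $m\ge2$, let $G[m]$ be obtained by replacing each vertex by a \textit{class} of $m$ pairwise nonadjacent vertices, and each edge by a complete bipartite graph between two classes.

\begin{theorem} \label{thm:homology}
Let $X=\calR_{G[m]}(\ff)$, let $d=3m^2|E(G)|$ be its dimension, and let $T=(\ff^*)^d$. Over every coefficient field,
\[
\big\|P_X-P_T\,\widetilde P_G\big\|\le3^N\left(\tfrac34\right)^m2^d .
\]
Here $P_T=(1+t)^d$ if $\ff=\cc$, and $P_T=2^d$ if $\ff=\rr$.
\end{theorem}

For example, let $G$ be a six-cycle. Then $\Ind(G)$ is homotopy equivalent to a wedge of two circles. So, for large $m$, nearly all the homology of the real Richardson cell lies in degree two, where its dimension is close to $2\cdot2^d$.

\begin{proof}
Let $K=\Ind(G)$. For $\sigma\in K$, let $X_\sigma\subset X$ be the open set on which $x_a\ne0$ for every vertex $a$ of $G[m]$ outside the classes in $\sigma$. These sets cover $X$, and $X_\sigma\cap X_\tau=X_{\sigma\cap\tau}$.

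On $X_\sigma$, the equation at $a$ can be solved for $y_a$ if the class of $a$ is in $\sigma$, and for $x_a'$ otherwise. So,
\[
X_\sigma\cong\Omega^{m|\sigma|}\times(\ff^*)^{d-2m|\sigma|},\qquad\Omega=\{(x,x')\in\ff^2:xx'+1\ne0\}.
\]
In particular, $X_\emptyset\cong T$. Over $\rr$, the space $\Omega$ has three components, all contractible. Over $\cc$, it is the complement in $\cc^2$ of a smooth curve isomorphic to $\cc^*$, and the Gysin sequence gives $P_\Omega=1+t+t^2$. In both cases $\|P_\Omega\|=3$, while $\|P_{\ff^*}\|=2$. Hence
\begin{equation} \label{eqn:small}
\|P_{X_\sigma}\|\le\left(\tfrac34\right)^m2^d\qquad\text{for }\sigma\ne\emptyset .
\end{equation}

We assemble these sets in a Mayer--Vietoris double complex. For $\sigma\subseteq\tau\in K$, let $[\sigma,\tau]$ be the face of $[0,1]^N$ on which the coordinates in $\sigma$ equal $1$ and those outside $\tau$ equal $0$. There are at most $3^N$ such faces, and they form a cubical complex $C$. Let
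\[
D=\bigoplus_{\sigma\subseteq\tau\in K}S_*(X_\sigma)\otimes[\sigma,\tau],
\]
where $S_*$ denotes singular chains. This is a subcomplex of the tensor product of $S_*(X)$ with the cellular chains of $C$, since passing to a face of $[\sigma,\tau]$ can only enlarge $\sigma$.

A singular simplex contained in some $X_\sigma$ is contained in a smallest one, say $X_{\sigma_0}$. It appears in $D$ with precisely the faces $[\sigma,\tau]$ for which $\sigma\supseteq\sigma_0$. Their union is star-shaped about the vertex $[\sigma_0,\sigma_0]$, hence contractible. So, the augmentation from $D$ to the chains subordinate to the cover is a quasi-isomorphism, and $H_*(D)\cong H_*(X)$.

Let $D'\subset D$ be the subcomplex of summands with $\sigma\ne\emptyset$. Filtering by the dimension of the face and using (\ref{eqn:small}) gives
\[
\dim H_*(D')\le3^N\left(\tfrac34\right)^m2^d .
\]
In $D/D'$, only the faces $[\emptyset,\tau]$ remain, and the cellular boundary removes one element of $\tau$ at a time. So, $D/D'$ is $S_*(T)$ tensored with the augmented chain complex of $K$, with $\tau$ in degree $|\tau|$. Its homology has Poincar\'e polynomial $P_T\widetilde P_G$. In the long exact sequence, the dimensions of the kernel and cokernel of $H_*(D)\to H_*(D/D')$ add up to $\dim H_*(D')$. This proves the inequality.
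\end{proof}

To apply the theorem, we need bipartite graphs with prescribed homology. The next lemma is a relative version of a known passage from simplicial complexes to bipartite graphs; see \cite{nr}.

Let $\calC$ and $\calF$ be families of nonempty subsets of a finite set $\Lambda$, and suppose $\calF$ covers $\Lambda$. Call $S\subseteq\Lambda$ \textit{admissible} if it meets every member of $\calC$ and contains no member of $\calF$. Let $A_*$ be the chain complex with the admissible sets as a basis, graded by cardinality. Its differential is the simplicial boundary with the inadmissible terms dropped.

\begin{lemma} \label{lem:sets}
From $\calC$ and $\calF$, one can construct in polynomial time a bipartite graph $G$ without isolated vertices such that $\widetilde H_{r+|\calF|-1}(\Ind(G))\cong H_r(A_*)$ for all $r$.
\end{lemma}

\begin{proof}
The left vertices are the elements of $\Lambda$, together with a new element $z_F$ for each $F\in\calF$. The right vertices are the members of $\calC$, together with the sets $\{z_F,\lambda\}$ for $\lambda\in F\in\calF$. Adjacency is membership.

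An independent set consists of a set $S'$ of left vertices and any collection of right vertices disjoint from $S'$. In the augmented chain complex, the independent sets for which $S'$ is disjoint from at least one right vertex span a subcomplex. Filter it by $|S'|$. The graded pieces are sums of augmented chain complexes of nonempty simplices, so the subcomplex is acyclic.

The quotient has as a basis the sets $S'$ meeting every right vertex. Such a set consists of some $S\subseteq\Lambda$ meeting every member of $\calC$, all $z_F$ with $F\not\subseteq S$, and any collection of $z_F$ with $F\subseteq S$. Those with $S$ admissible span a subcomplex, which is $A_*$ shifted by $|\calF|$. The quotient by this subcomplex is acyclic, by filtering by $|S|$ as before.
\end{proof}

Given a simplicial complex other than a simplex, take $\calC=\emptyset$ and let $\calF$ be its set of nonfaces. Then $\Ind(G)$ has the same reduced homology as this complex, up to a shift. Theorem \ref{thm:homology} then gives the universality described in the abstract.

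\begin{corollary} \label{cor:torsion}
For every prime $p$ and every $\varepsilon>0$, there is a Richardson cell $X$ in type A such that, for both $\ff=\rr$ and $\ff=\cc$,
\[
\dim H_*(X(\ff);\mathbb{Q})<\varepsilon\cdot\dim H_*(X(\ff);\mathbb{Z}/p).
\]
In particular, its integral homology has $p$-torsion.
\end{corollary}

\begin{proof}
Start from a complex whose only reduced integral homology group is $\mathbb{Z}/p$. Then $\|\widetilde P_G\|$ is $0$ over $\mathbb{Q}$ and $2$ over $\mathbb{Z}/p$. Take $m$ large in Theorem \ref{thm:homology}.
\end{proof}

\section{Complexity} \label{sec:complexity}

In this section, permutations are given in one-line notation and integers in binary. Completeness refers to polynomial time many-one reductions.

\begin{theorem} \label{thm:main}
Fix $0<\delta<1$.
\begin{itemize}
\item[(i)] Given $u,v\in\mathfrak{S}_n$ and integers $i$ and $k$, deciding whether $\dim\Ext^i(M_u,M_v)\ge k$ is $\PSPACE$-complete.
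\item[(ii)] Computing $\dim\Ext^i(M_u,M_v)$ to within a factor of $2^{n^{1-\delta}}$ is $\PSPACE$-hard.
\item[(iii)] For $\ff=\rr$ or $\cc$ and any fixed field $\Bbbk$, computing $\dim H_i(\calR_{u,v}(\ff);\Bbbk)$ to within a factor of $2^{n^{1-\delta}}$ is $\PSPACE$-hard.
\end{itemize}
\end{theorem}

Theorem \ref{thm:homology} only determines homology up to an error. So, we need graphs whose independence complexes have either some homology or none at all. The following lemma provides them. It uses the cubical complex of solutions of a Boolean formula, whose connectivity was shown to be $\PSPACE$-complete in \cite{gkmp}.

\begin{lemma} \label{lem:machine}
Fix a language in $\PSPACE$. From an input string, one can compute in polynomial time a bipartite graph $G$ without isolated vertices and an integer $r$ with the following properties, over every field. If the string is not in the language, then $\widetilde P_G=0$. If it is, then the coefficient of $t^r$ in $\widetilde P_G$ is positive.
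\end{lemma}

\begin{proof}
Take a deterministic polynomial space machine for the language. Encode its configurations as strings of a fixed polynomial length $s$, so that it halts within $2^s-1$ steps. Extend its transition function to all strings of length $s$, with halting configurations fixed. A \textit{state} is such a string together with a counter in $\{0,\dots,2^s-1\}$. Let $\iota$ be the initial configuration with counter $0$, and let $o$ be a fixed non-accepting string with full counter.

Define a map $f$ on states as follows. If the counter is not full, perform one step and increase the counter. If it is full, go to $\iota$ when the configuration is accepting, and to $o$ otherwise. The map $f$ is computed by a circuit of polynomial size, and $o$ is its only fixed point. Let $\Sigma$ be the graph on states with an edge from $\xi$ to $f(\xi)$ for each $\xi\ne o$. Every state eventually reaches $\iota$ or $o$. If the machine rejects, $\iota$ also reaches $o$, and $\Sigma$ is a tree. If it accepts, $\iota$ lies on a cycle of $f$ avoiding $o$, and $\Sigma$ is disconnected.

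We now realize $\Sigma$ by a formula. Its variables are four registers $\xi,\xi',\zeta,\zeta'$, each holding a state, one variable for each gate of the circuit, and a pair $\pi\in\{0,1\}^2$ of control bits. Its constraints are:
\begin{itemize}
\item if $\pi\ne11$, then $\xi=\xi'$;
\item if $\pi\ne00$, then $\zeta=\zeta'$;
\item if $\pi=10$, then $\xi\ne o$, the gates have their correct values on input $\xi$, and $\zeta$ is the output;
\item if $\pi=01$, then $\xi=\zeta$.
\end{itemize}
These are expressed by polynomially many clauses, none containing a variable together with its negation. Let $\nu$ be the number of variables, and let $Q\subset[0,1]^\nu$ be the union of the faces all of whose vertices are solutions.

Let $Q_\pi$ be the slice of $Q$ over a vertex $\pi$ of the control square. Over any face of this square, $Q$ is the product of that face with the intersection of the slices at its vertices. The slice $Q_{00}$ is a disjoint union of cubes, one for each value of $\xi$. Likewise, $Q_{11}$ has one cube for each value of $\zeta$, and $Q_{01}$ has one cube for each common value $\xi=\zeta$. The slice $Q_{10}$ consists of isolated points, one for each $\xi\ne o$, with $\zeta=f(\xi)$. Both $Q_{10}$ and $Q_{01}$ lie in $Q_{00}\cap Q_{11}$. They are disjoint, because $f(\xi)\ne\xi$ for $\xi\ne o$.

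So, $Q$ consists of $Q_{00}$ and $Q_{11}$, joined by a cylinder on $Q_{10}$ and a cylinder on $Q_{01}$. The second cylinder joins the two cubes belonging to each state. The first joins the cube of $\xi$ to the cube of $f(\xi)$. Thus $Q$ is homotopy equivalent to $\Sigma$.

Fix a vertex of $Q$, say the one with $\xi=\xi'=o$ and all other variables $0$. Let $\Lambda$ be the set of literals and $\calC$ the set of clauses. Let $\calF$ consist of the $\nu$ pairs of opposite literals, together with the set of all literals true at the fixed vertex. Identify a face of the cube with the set of literals true on all of it. A face lies in $Q$ exactly when this set meets every clause. So, the admissible sets of size $\nu-j$ are the $j$-dimensional faces of $Q$ other than the fixed vertex. Removing a literal frees one coordinate. Up to signs of basis elements, $A_*$ is therefore the cellular cochain complex of $Q$ relative to this vertex. The graph $G$ of Lemma \ref{lem:sets} satisfies
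\[
\widetilde H_{2\nu-j}(\Ind(G))\cong\widetilde H^j(\Sigma)\qquad\text{for all }j .
\]
Take $r=2\nu+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first prove hardness. Let $G$ and $r$ be as in Lemma \ref{lem:machine}, and let $N$ be the number of vertices of $G$. Choose the least $m\ge2$ such that
\[
3^N\left(\tfrac34\right)^m\le\frac1{4(d+1)},\qquad d=3m^2|E(G)| .
\]
Then $m=O(N)$. So, the permutations defining $X=\calR_{G[m]}(\ff)$ lie in $\mathfrak{S}_n$ with $n$ polynomial in $N$, and can be written down in polynomial time. Put $\Delta=2^d/(4(d+1))$, and note that $\Delta\ge1$. Put $j=r$ if $\ff=\rr$, and $j=r+\lfloor d/2\rfloor$ if $\ff=\cc$.

If the input is not in the language, Theorem \ref{thm:homology} gives $\|P_X\|\le\Delta$. If it is in the language, the coefficient of $t^j$ in $P_T\widetilde P_G$ is at least $\binom d{\lfloor d/2\rfloor}\ge4\Delta$. Theorem \ref{thm:homology} then gives $\dim H_j(X)\ge3\Delta$. By Theorem \ref{thm:ext}, taking $i=d-j$ and $k=\lceil2\Delta\rceil$ proves hardness in (i).

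To widen the gap, replace $G[m]$ by $l$ disjoint copies, where $l$ is an integer with $l^\delta\ge2n$ and $l=n^{O(1)}$. By Theorem \ref{thm:realization}, the new Richardson cell is $X^l$, and its permutations lie in $\mathfrak{S}_{ln}$. By the K\"unneth formula, $\dim H_{lj}(X^l)$ is at most $\Delta^l$ in the first case and at least $(3\Delta)^l$ in the second. Since $l\ge2(ln)^{1-\delta}$, the ratio $3^l$ exceeds the square of $2^{(ln)^{1-\delta}}$. This proves (iii), and (ii) follows from Theorem \ref{thm:ext}.

It remains to compute the dimensions in polynomial space. Let $\mu$ and $\lambda$ be the highest weights of $M_u$ and $M_v$, and let $\mathfrak n$ be the Lie algebra of strictly upper triangular matrices. By Delorme's theorem \cite[Theorem 6.15]{humphreys}, $\Ext^i(M_u,M_v)$ is the $\mu$-weight space of $H^i(\mathfrak n,M_v)$. This is the cohomology of the $\mu$-weight part of the Chevalley--Eilenberg complex $\bigwedge^\bullet\mathfrak n^*\otimes M_v$.

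A basis element of this part is a set of positive roots together with a Poincar\'e--Birkhoff--Witt monomial. The degree of the monomial is at most the height of $\lambda-\mu$, which is at most $n^3$. So, basis elements have descriptions of polynomial length. An entry of a differential is found by straightening words of polynomial length in the matrix units. Each use of a commutation relation shortens a word or removes one of its inversions. The recursion therefore has polynomial depth and bounded branching, and a depth-first search evaluates the entry in polynomial space.

The differentials are thus integer matrices of size $2^{n^{O(1)}}$, with entries computable in polynomial space. The rank of an integer matrix is computable in space polylogarithmic in its size \cite{borodin,bgh}. Running this algorithm, and recomputing entries as they are needed, gives the ranks in space polynomial in $n$.
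\end{proof}

\begin{corollary} \label{cor:norule}
Consider the function $(u,v,i)\mapsto\dim\Ext^i(M_u,M_v)$.
\begin{itemize}
\item[(i)] If it has a signed combinatorial interpretation, or is computable in polynomial time from quantities that have one, then $\PSPACE=\mathsf{P}^{\#\mathsf{P}}$.
\item[(ii)] If it is within a factor of $2^{n^{1-\delta}}$ of a function with a combinatorial interpretation, then $\PSPACE=\mathsf{PH}$ and the polynomial hierarchy collapses.
\end{itemize}
The same statements hold for the Betti numbers of real Richardson cells.
\end{corollary}

\begin{proof}
In (i), the function is computable in polynomial time with a $\#\mathsf{P}$ oracle, so Theorem \ref{thm:main} gives the claim. For (ii), Stockmeyer \cite{stockmeyer} showed that every function in $\#\mathsf{P}$ can be approximated within a factor of two in polynomial time with a $\Sigma_2^{\mathsf{P}}$ oracle. Theorem \ref{thm:main}, applied with $\delta/2$, then places $\PSPACE$ in the third level of the hierarchy.
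\end{proof}

\begin{remark}
The hardness statements extend to types B, C and D, since a Richardson cell indexed by elements of a parabolic subgroup of type A is a Richardson cell of type A. Our permutations $v$ are not Grassmannian, however. We do not know whether Theorem \ref{thm:main} holds for positroid varieties, which are the unions of Deodhar components indexed by Go-diagrams with a fixed pair of permutations.
\end{remark}

\end{document}
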